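\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\HH{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\EE{\mathcal{E}}
\def\BB{\mathcal{P}}
\def\GG{\mathcal{S}}
\def\half{\tfrac{1}{2}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\meas}{meas}

\title[Positive and Negative Maxima of Hardy's $Z$-Function]{The Order of the Positive and Negative Maxima of Hardy's $Z$-Function in Typical Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z(t)$ be Hardy's function. We prove unconditionally that, for $t\in[T,2T]$ outside a set of arbitrarily small proportion,
\[\max_{0\le h\le1}Z(t+h)\asymp\max_{0\le h\le1}-Z(t+h)\asymp\frac{\log T}{(\log\log T)^{3/4}}.\]
We also determine the order of both maxima on intervals of length $(\log T)^\theta$, unconditionally for $0<\theta<3$ and under the Riemann Hypothesis for every $\theta>0$. For each sign we obtain lower bounds of the expected order for the large deviations and for all positive moments. These results follow from one inequality, which transfers large values of a random Euler product to large values of both signs of $Z(t)$.
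\end{abstract}

\maketitle

\section{Introduction}
The Riemann zeta function satisfies $\zeta(s)=\chi(s)\zeta(1-s)$, and on the critical line $\chi(\half+it)=e^{-2i\vartheta(t)}$, where $\vartheta$ is real and
\[\vartheta'(t)=\half\log\frac{t}{2\pi}+O(t^{-2}).\]
Consequently Hardy's function
\[Z(t):=e^{i\vartheta(t)}\zeta\left(\half+it\right)\]
is real and has the same modulus as $\zeta(\half+it)$. We write $Z^\pm:=\max(0,\pm Z)$, and $\log_k$ for the $k$-th iterated logarithm.

A large value of $|\zeta(\half+it)|$ is a large value of $Z^+$ or of $Z^-$. The basic question is whether both signs reach the full size of $|\zeta|$. Gonek and Ivi\'c \cite{GI} showed that each sign occurs on a set of positive proportion. Ivi\'c found values of each sign of size $(\log T)^{1/4}$ in short intervals (see \cite{Ma}). Using the resonance method \cite{So} in the form given by Bondarenko and Seip \cite{BS}, Mahatab \cite{Ma} obtained
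\[\max_{T^{3/4}\le t\le T}Z^\pm(t)\gg\exp\left(\left(\half-\epsilon\right)\sqrt{\frac{\log T\log_3T}{\log_2T}}\right).\]
Other $L$-functions are treated in \cite{HMV}. Such bounds do not compare the maximum of $Z^+$ with that of $Z^-$. Indeed, on intervals this long the size of the maximum of $|\zeta|$ is itself unknown.

More is known on typical short intervals. For fixed $\theta\ge0$ put $H=(\log T)^\theta$ and
\[A_0(T):=\frac{\log T}{(\log_2T)^{3/4}},\qquad
A_\theta(T):=\frac{(\log T)^{\sqrt{1+\theta}}}{(\log_2T)^{1/(4\sqrt{1+\theta})}}\quad(\theta>0).\]
Fyodorov, Hiary and Keating \cite{FHK} predicted that the maximum of $|\zeta|$ on a typical unit interval has order $A_0(T)$. After the work in \cite{Na,ABBRS,Ha2}, this was proved by Arguin, Bourgade and Radziwi{\l}{\l} \cite{ABR1,ABR2}. For $\theta>0$ the power of $\log T$ was found in \cite{AOR}, and the power of $\log_2T$ was found for a random model in \cite{ADH}. We shall quote the following upper bound. For every $\epsilon>0$ there is a $C$ such that, for large $T$,
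\begin{equation}\label{eq:upper}
\meas\Big\{t\in[T,2T]:\ \max_{|h|\le H}|Z(t+h)|>CA_\theta(T)\Big\}\le\epsilon T.
\end{equation}
This holds for $\theta=0$ by \cite[Theorem~1]{ABR1}, for $0<\theta<3$ by \cite[Corollary~1.3]{AB}, and for all $\theta$ under the Riemann Hypothesis (RH) by \cite[Corollary~3.1]{ABRo}.

These works concern $|Z|$. We prove that each sign attains the same order.

\begin{thm}\label{thm:max}
Fix $\theta\ge0$ and $\epsilon>0$, and let $H=(\log T)^\theta$. There is a $C$ such that the following holds for large $T$ and all $t\in[T,2T]$ outside a set of measure at most $\epsilon T$.
\begin{itemize}
\item[(A)] There are $t_+,t_-\in[t,t+H]$ with $|t_+-t_-|\le C/\log T$ and
\[Z(t_+)\ge A_\theta(T)/C,\qquad Z(t_-)\le-A_\theta(T)/C.\]
\item[(B)] If $\theta<3$, or if RH holds, then for each sign
\[A_\theta(T)/C\le\max_{0\le h\le H}Z^\pm(t+h)\le CA_\theta(T).\]
\end{itemize}
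\end{thm}

Thus in the range of (B), the highest and the lowest value of $Z$ in a typical interval have a bounded ratio. We also bound the frequency of large values of each sign.

\begin{thm}\label{thm:tail}
For each sign and for large $T$ the following hold.
\begin{itemize}
\item[(A)] Fix $0<\alpha_1<\alpha_2$. Uniformly for $\alpha_1\log_2T\le V\le\alpha_2\log_2T$,
\[\meas\{t\in[T,2T]:\ Z^\pm(t)\ge e^V\}\gg\frac{T}{\sqrt{\log_2T}}\exp\left(-\frac{V^2}{\log_2T}\right).\]
\item[(B)] For every fixed real $q>0$,
\[\int_T^{2T}Z^\pm(t)^{2q}\,dt\gg T(\log T)^{q^2}.\]
\end{itemize}
\end{thm}

For the corresponding lower bounds for $|Z|$, see \cite{AC} and \cite{HS}. Part (A) is sharp for $V\sim\alpha\log_2T$ with $\alpha<2$ by \cite{AB}, and part (B) is sharp for $q\le2$ by \cite{HRS}. Under RH they are sharp for all $\alpha$ and $q$ by \cite{ABRo,Ha1}.

Both theorems come from a comparison with a random Euler product. Let $z=(z_p)$ be independent random variables, indexed by the primes and uniform on the unit circle, with probability $\PP$ and expectation $\E$. Put
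\[z^h:=(z_pp^{-ih})_p,\qquad P_X(z):=\Re\sum_{p\le X}\left(\frac{z_p}{\sqrt p}+\frac{z_p^2}{2p}\right).\]
Let $\tau$ be uniform on $[T,2T]$, with probability $\PP_T$ and expectation $\E_T$. Let $\GG(V,C)$ be the set of $t$ such that, for \emph{both} signs,
\[\meas\left\{|u|\le\frac{C}{\log T}:\ Z^\pm(t+u)\ge e^{V-C}\right\}\ge\frac1{C\log T}.\]

\begin{thm}\label{thm:comp}
Given $\beta\ge1$ and $0<\epsilon<1$, there is a $\delta>0$ with the following property. For every $B\ge1$ there is a $C$ such that, for large $T$ and $X=T^\delta$, uniformly over non-empty finite sets $\HH\subset[0,T]$ and real $V$,
\[\PP_T\big(\tau+h\in\GG(V,C)\text{ for some }h\in\HH\big)\ge(1-\epsilon)\,\PP\Big(\max_{h\in\HH}P_X(z^h)\ge V\Big)-6\Delta,\]
where
\[\Delta:=\E\min\Bigg(1,\sum_{\substack{h\in\HH\\|P_X(z^h)-V|>B}}e^{\beta(P_X(z^h)-V)}\Bigg).\]
\end{thm}

As in Hardy's argument and in \cite{Ma}, we detect both signs with a non-negative weight against which $Z$ cancels and $|Z|$ does not. Here the weight has to find the highest point of each interval. We therefore use a vector $(R_h)_{h\in\HH}$ of resonators, with $|R_h|^2$ approximating the Gibbs weight of $h$ in the random model. The derivatives of the Gibbs weights are controlled independently of $|\HH|$, and this lets us take the $R_h$ short. We then show that no short resonator can disturb the sign changes detected by Selberg's mollifier \cite{Se}. The proof does not use the lower bound of \cite{ABR2}, and so gives a new proof of the tightness of the lower tail established there.

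We do not improve the known bounds for the maximum over all of $[T,2T]$. Also, our comparison of the two signs is only up to constant factors, so it does not show that each sign has density $\half$, as conjectured in \cite{GI}.

The resonator is built in Section~\ref{sec:res}. Sections~\ref{sec:euler} and~\ref{sec:sign} contain estimates valid for every short resonator. Theorem~\ref{thm:comp} is proved in Section~\ref{sec:comp}, and Theorems~\ref{thm:max} and~\ref{thm:tail} in Section~\ref{sec:main}.

\section{A Vector-Valued Resonator}\label{sec:res}
Extend $p\mapsto z_p$ to a completely multiplicative function $z(r)$ on the positive rationals. A \emph{polynomial of length $L$} is a sum $D(z)=\sum d_{a/b}\,z(a/b)$ over reduced fractions with $ab\le L$. Lengths multiply under products, and are unchanged by conjugation and by $z\mapsto z^u$. For any function $f(z)$, we write $f[t]$ for its value at $z_p=p^{-it}$. We put $\|f\|_q=(\E|f|^q)^{1/q}$ and $\|f\|=\|f\|_2$, where $|\cdot|$ is the Euclidean norm if $f$ is vector-valued.

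The frequencies $\log(a/b)$ of a polynomial of length $L$ are at least $1/(2L)$ apart. By the Montgomery--Vaughan theorem \cite{MV}, for every interval $I$,
\begin{equation}\label{eq:mv}
\int_I|D[t]|^2dt=(|I|+O(L))\|D\|^2.
\end{equation}
By polarization, the same holds for $D_1\overline{D_2}$, with error $O(L\|D_1\|\|D_2\|)$.

Given $Y\ge3$, we split the primes up to $Y$ into the blocks
\[\BB_j:=\{p:\ e^{-j-1}\log Y<\log p\le e^{-j}\log Y\},\qquad j\ge0.\]
Empty blocks are ignored. By Mertens' theorem, $\sum_{p\in\BB_j}1/p\ll1$. We write $\partial_p$ for the derivative with respect to $\arg z_p$.

\begin{prop}\label{prop:res}
For $\beta\ge1$ and $0<\epsilon<1$ there is a $\Lambda\ge1$ with the following property. Let $X\ge3$, let $\HH$ be a finite set, and let $\Psi$ be a Lipschitz function of $(z_p)_{p\le X}$ with values in $\C^\HH$ such that
\[\|\partial_p\Psi\|\le\beta p^{-1/2}\|\Psi\|\qquad(p\le X).\]
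Then there is a vector $R=(R_h)_{h\in\HH}$ of polynomials of length $X^\Lambda$ with
\[\|R-\Psi\|\le\epsilon\|\Psi\|,\qquad\|R\|_4\le(1+\epsilon)\|\Psi\|_4.\]
\end{prop}

To control the fourth moment we use the analyticity of a semigroup together with a conformal map. This device is adapted from work on the Hamming cube by Mendel and Naor \cite{MN} and by Eskenazis and Ivanisvili \cite{EI}.

\begin{proof}
Take the blocks with $Y=X$. For $r=\prod p^{v_p}$ let $\Omega_j(r)=\sum_{p\in\BB_j}|v_p|$, and let $N_j(w)$ be the operator that multiplies $z(r)$ by $w^{\Omega_j(r)}$. All $L^q$ spaces in this proof are $\C^\HH$-valued.

For $|w|\le1$, the operator $N_j(w)$ is a contraction on $L^2$. For $0\le w<1$ it is convolution with a product of Poisson kernels, hence a contraction on every $L^q$. Apply Stein's interpolation theorem between $L^\infty$ and $L^2$ to
\[x\mapsto N_j\big(\exp(-s_0e^{i\varphi x})\big),\qquad0\le\Re x\le1,\]
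where $s_0>0$ and $|\varphi|\le\pi/2$ (compare \cite[Chapter~III]{St}). It shows that $N_j(w)$ is a contraction on $L^4$ for $w$ in
\[\mathcal W:=\{0\}\cup\{e^{-s}:\ |\arg s|\le\pi/4\}.\]

For a small absolute $a>0$, the function $\psi(v)=1-(1-v)^a$ maps the open unit disc into $\mathcal W$. To see this, let $w=\psi(v)$, so that $|1-w|\le2^a$ and $|\arg(1-w)|\le a\pi/2$. The disc $|w|\le e^{-\pi}$ lies in $\mathcal W$. If $|w|>e^{-\pi}$ and $a$ is small, then $\Re w>0$ and $|\arg w|\ll a|1-w|$, while $-\log|w|\ge1-|w|\ge|1-w|/2$. So again $w\in\mathcal W$.

Expand $N_j(\psi(v))=\sum_{d\ge0}N_{j,d}v^d$. By Cauchy's formula, each $N_{j,d}$ is a contraction on $L^2$ and $L^4$. Since $\psi(0)=0$, it annihilates $z(r)$ when $\Omega_j(r)>d$. For a small $\gamma>0$ put
\[\gamma_j=\frac{\gamma}{(j+1)^4},\qquad d_j=\lceil\gamma_j^{-2/a}\rceil,\qquad S_j=\sum_{d\le d_j}N_{j,d}\,(1-\gamma_j^{1/a})^d.\]
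As $\psi(1-\gamma_j^{1/a})=1-\gamma_j$, the norm of $S_j-N_j(1-\gamma_j)$ on $L^2$ and on $L^4$ is at most $\gamma_j^{-1/a}\exp(-\gamma_j^{-1/a})\le\gamma_j$. Hence
\begin{equation}\label{eq:op}
\prod_jS_j-\prod_jN_j(1-\gamma_j)\quad\text{has norm }O(\gamma)\text{ on }L^2\text{ and }L^4.
\end{equation}

Let $R=(\prod_jS_j)\Psi$. Its components have length $X^\Lambda$ with $\Lambda=\sum_{j\ge0}d_je^{-j}<\infty$, and $\|R\|_4\le(1+O(\gamma))\|\Psi\|_4$. Since
\[\big(1-(1-\gamma_j)^{\Omega_j(r)}\big)^2\le\gamma_j\Omega_j(r)\le\gamma_j\sum_{p\in\BB_j}v_p^2,\]
Parseval's identity gives
\[\|N_j(1-\gamma_j)\Psi-\Psi\|^2\le\gamma_j\sum_{p\in\BB_j}\|\partial_p\Psi\|^2\ll\gamma_j\beta^2\|\Psi\|^2.\]
Telescoping over $j$ and using \eqref{eq:op}, we get $\|R-\Psi\|\ll\beta\sqrt\gamma\,\|\Psi\|$. It remains to choose $\gamma$ small in terms of $\beta$ and $\epsilon$.
\end{proof}

\section{Resonators and Euler Products}\label{sec:euler}
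We have little information about the individual polynomials $R_h$. The estimates in this section and the next therefore depend only on their length.

\begin{lem}\label{lem:exp}
Let $D$ have length $L$, let $\sigma>0$, and let $(c_p)$ be a finitely supported complex sequence. Then
\[\E|D|^2\exp\Big(\Re\sum_pc_pz_p\Big)\le L^\sigma\exp\left(\sum_p|c_p|^2\Big(1+\frac1{\sigma\log p}\Big)\right)\|D\|^2.\]
\end{lem}
\begin{proof}
Let $w$ be uniform on the circle, let $f=\sum f_lw^l$ be a Laurent polynomial, and let $s>0$. We claim that
\[\E|f|^2e^{\Re cw}\le e^{|c|^2(1+1/s)}\sum_le^{s|l|}|f_l|^2.\]
This is clear if $|c|\ge1$. Otherwise it follows from $e^{\Re cw}\le1+\Re cw+|c|^2$ and
\[\E|f|^2\Re cw\le|c|\sum_l|f_lf_{l+1}|\le s\sum_{l\ne0}|f_l|^2+\frac{|c|^2}{2s}\sum_l|f_l|^2.\]
In the last step we used $|c|xy\le sx^2+|c|^2y^2/(4s)$, with $x$ the factor whose index is farther from $0$.

Inequalities between positive semidefinite Hermitian forms are preserved by tensor products. Take $s=\sigma\log p$ in the variable $z_p$. The coefficient of $z(a/b)$ then receives the weight $(ab)^\sigma\le L^\sigma$.
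\end{proof}

For $Y\ge3$ and $K\ge1$ define
\[Q_j(z):=\sum_{p\in\BB_j}\frac{z_p}{\sqrt p},\qquad\ell_j:=2\lceil Ke^{3j/4}\rceil,\qquad\EE:=\prod_j\left(1+c_0e^{4|Q_j|-\ell_j/5}\right)-1,\]
where $c_0$ is a large absolute constant. Note that $\sum_j\ell_je^{-j}\le13K$. As in \cite{Ha1,RS}, we shall truncate Taylor series block by block, and $\EE$ will bound the resulting errors.

\begin{lem}\label{lem:err}
For $\Lambda\ge1$ and $0<\epsilon<1$ there is a $K=K(\Lambda,\epsilon)$ such that, for all $Y\ge3$ and all $D$ of length $Y^\Lambda$,
\[\|D\EE\|\le\epsilon\|D\|,\qquad\|DQ_j\|\ll\Lambda e^{j/2}\|D\|.\]
The same bounds hold with $\EE(z^u)$ and $Q_j(z^u)$ for any real $u$.
\end{lem}
\begin{proof}
Let $J$ be a non-empty set of indices with largest element $j^*$. Use $e^{8|Q|}\le\sum_{w^4=1}e^{16\Re wQ}$, and apply Lemma~\ref{lem:exp} with $\sigma=e^{j^*/2}/\log Y$. This gives
\[\E|D|^2\prod_{j\in J}e^{8|Q_j|}\le\|D\|^2\prod_{j\in J}\exp\big(O(\Lambda e^{j/2})\big).\]
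The case $J=\{j\}$ implies the second bound. Expanding $\EE$ as a sum over $J$ and using the triangle inequality, we get
\[\|D\EE\|\le\|D\|\Big(\prod_j\big(1+\exp(O(\Lambda e^{j/2})-\ell_j/5)\big)-1\Big),\]
which is at most $\epsilon\|D\|$ for large $K$. For the last assertion, replace $D(z)$ by $D(z^{-u})$.
\end{proof}

\begin{lem}\label{lem:char}
Let $K=K(\Lambda,\epsilon)$, $X\ge3$ and $X^{\Lambda+26K}\le T^{1/2}$. If $D$ has length $X^\Lambda$, $h$ is real and $-1\le\xi\le1$, then
\[\E_T|D[\tau]|^2e^{i\xi P_X[\tau+h]}=\E|D(z)|^2e^{i\xi P_X(z^h)}+O\big((\epsilon+T^{-1/2})\|D\|^2\big).\]
\end{lem}
\begin{proof}
Take $Y=X$, and let $P^{(j)}$ be the part of $P_X$ coming from $\BB_j$. Put
\[\Pi=\prod_j\sum_{d<\ell_j}\frac{(i\xi P^{(j)})^d}{d!},\qquad\EE'=\prod_j\left(1+\frac{(P^{(j)})^{\ell_j}}{\ell_j!}\right)-1.\]
Both are polynomials of length $X^{26K}$. Since $P^{(j)}$ is real and $\ell_j$ is even, $|\Pi-e^{i\xi P_X}|\le\EE'$. Moreover $\EE'\le\EE$, because $|P^{(j)}|\le|Q_j|+O(1)$ and $x^\ell/\ell!\le e^{ex-\ell}$ for $x\ge0$.

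By Cauchy--Schwarz, \eqref{eq:mv} and Lemma~\ref{lem:err}, replacing the exponential by $\Pi$ costs $O(\epsilon\|D\|^2)$ on either side. Now apply the polarized form of \eqref{eq:mv} to $D(z)\Pi(z^h)$ and $D(z)$. Both have norm at most $2\|D\|$.
\end{proof}

\section{Resonators and the Sign of $Z(t)$}\label{sec:sign}
The aim of this section is the following proposition.

\begin{prop}\label{prop:sign}
For $0<\epsilon<1$ there is an $\eta>0$ with the following property. For every $\delta\in(0,\eta]$ there is a $C$ such that, for large $T$, $X=T^\delta$ and every $D$ of length $T^\eta$,
\[\frac1T\int_T^{3T}|D[t]|^2\,\one\big(t\notin\GG(P_X[t],C)\big)\,dt\ll\epsilon\|D\|^2.\]
The implied constant is absolute.
\end{prop}

Put $K=K(1,\epsilon)$, $\eta=1/(2000K)$, $Y=T^\eta$ and
\[\zeta_Y(z):=\prod_{p\le Y}\left(1-\frac{z_p}{\sqrt p}\right)^{-1},\qquad f_j(w):=\prod_{p\in\BB_j}\left(1-\frac{wz_p}{\sqrt p}\right)^{1/2}.\]
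Let $M_j$ and $\widetilde M_j$ be the Taylor polynomials of degree $\ell_j$ of $f_j$ and $1/f_j$ about $0$, evaluated at $w=1$. Define $M=\prod M_j$ and $\widetilde M=\prod\widetilde M_j$. These are sums over integers $n\le Y^{13K}=T^{0.0065}$, with coefficients bounded by $1$.

For $|w|\le5/4$ we have $\log f_j(w)=-wQ_j/2+O(1)$. Cauchy's estimate gives
\[|M_j/f_j(1)-1|+|\widetilde M_jf_j(1)-1|\ll e^{2|Q_j|-\ell_j/5}.\]
Multiplying over $j$, we obtain
\begin{equation}\label{eq:moll}
|\zeta_YM^2-1|\le\EE,\qquad\big|\zeta_Y|M|^2-\widetilde M\,\overline M\big|\le2\EE.
\end{equation}
The second bound holds because both terms are within $\EE$ of $\zeta_Y/|\zeta_Y|$.

Write $\widehat\kappa(\xi)=\int\kappa(u)e^{i\xi u}du$. Fix a Schwartz function $k_0\ge0$ of integral $1$, with $\widehat{k_0}$ supported in $[-1,1]$. Put
\[\lambda=\epsilon^2\log Y,\qquad k(u)=\lambda k_0(\lambda u),\qquad F(t)=Z(t)|M[t]|^2.\]

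\begin{lem}\label{lem:ms}
Let $D$ have length $Y$ and $\|D\|=1$, and let $d\mu=T^{-1}|D[t]|^2dt$ on $[T/2,4T]$. For large $T$, with absolute implied constants,
\begin{align}
\int\left|\int\zeta\left(\half+it+iu\right)M[t+u]^2k(u)\,du-1\right|^2d\mu(t)&\ll\epsilon^2,\label{eq:a}\\
\int\left|\int F(t+u)k(u)\,du\right|^2d\mu(t)&\ll\epsilon^2,\label{eq:b}\\
\int F(t)^2d\mu(t)&\ll K.\label{eq:c}
\end{align}
\end{lem}
\begin{proof}
We use the bounds $|M|^2\le T^{0.013}$ and $\zeta(\half+it)\ll(1+|t|)^{1/4}$, and the approximation \cite[Theorem~4.11]{Ti}
\begin{equation}\label{eq:afe}
\zeta\left(\half+it\right)=\sum_{n\le5T}n^{-1/2-it}+O(T^{-1/2})\qquad(T/4\le t\le5T).
\end{equation}
All our kernels decay rapidly, so the range $|u|>T^{1/2}$ is negligible.

Insert \eqref{eq:afe} into the inner integral in \eqref{eq:a}. By the support of $\widehat k$, only terms with $n\le e^\lambda\le Y$ survive. So this integral is $U_0[t]+O(T^{-1/3})$, where
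\[U_0(z)=\int\zeta_Y(z^u)M(z^u)^2k(u)\,du\]
is a polynomial of length $Y$. (A similar smoothing is used in \cite{ABR2}.) By \eqref{eq:moll}, Lemma~\ref{lem:err} and Minkowski's inequality, $\|D(U_0-1)\|\le\epsilon$. Now \eqref{eq:mv} gives \eqref{eq:a}.

We treat \eqref{eq:b} and \eqref{eq:c} together. Fix a smooth real function $\phi$ supported in $[-1/20,2]$, with $\phi(x)+\phi(-x)=1$ for $|x|\le1$. Define $k_1$ by $\widehat{k_1}(\xi)=\phi(\xi/\log T)$, and let $\kappa$ be either $k$ or $k_1$.

Split $[T/2,4T]$ into intervals $I$ of length $\asymp T^{2/3}$, and let $\nu$ be the value of $\vartheta'$ at a point of $I$. For $t\in I$ and $|u|\le T^{1/2}$ we have $\vartheta(t+u)=\vartheta(t)+\nu u+O(|u|T^{-1/3})$. Using this first and then \eqref{eq:afe}, we find
\begin{equation}\label{eq:lin}
\int F(t+u)\kappa(u)\,du=e^{i\vartheta(t)}U[t]+O(T^{-1/20}),
\end{equation}
where
\[U(z)=\int\sum_{n\le5T}\frac{z(n)}{n^{1/2+iu}}\,|M(z^u)|^2e^{i\nu u}\kappa(u)\,du.\]
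When $|M|^2$ is expanded, the term $z(na/b)$ carries the factor $\widehat\kappa(\nu-\log(na/b))$. This vanishes unless $na/b\le T^{0.55}$. Thus $DU$ has length $T^{0.6}$, and \eqref{eq:mv} gives
\begin{equation}\label{eq:I}
\int_I|D[t]U[t]|^2dt\ll|I|\,\|DU\|^2.
\end{equation}

The same support condition lets us write
\[U=\sum_r\frac{z(r)}{\sqrt r}\,g(\nu-\log r),\qquad g(\xi):=\int\zeta_Y(z^u)|M(z^u)|^2\kappa(u)e^{i\xi u}du,\]
where $r$ runs over the integers up to $T$ with no prime factor $\le Y$. Both $D$ and $g$ depend only on the $z_p$ with $p\le Y$. Hence
\[\|DU\|^2=\E|D|^2\sum_r\frac{|g(\nu-\log r)|^2}{r}.\]
By the upper bound sieve, the $r>1$ with $\log r$ in a given unit interval have $\sum1/r\ll1/\log Y$. On a unit interval, $\sup|g|^2\ll\int(|g|^2+|g'|^2)$. By Plancherel's theorem, \eqref{eq:moll} and Lemma~\ref{lem:err}, the terms $r>1$ therefore contribute
\[\ll\frac1{\log Y}\int\|D\,\zeta_Y(z^u)M(z^u)^2\|^2(1+u^2)|\kappa(u)|^2du\ll\frac1{\log Y}\int(1+u^2)|\kappa(u)|^2du.\]
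This is $O(\epsilon^2)$ for $\kappa=k$ and $O(K)$ for $\kappa=k_1$.

The term $r=1$ is $\|Dg(\nu)\|^2$, which is $O(1)$ by Minkowski's inequality. For $\kappa=k$ we can do better. The polynomial $\widetilde M\,\overline M$ has length $T^{0.013}$, while $\nu\sim\half\log T$, so its integral against $k(u)e^{i\nu u}$ vanishes. The second bound in \eqref{eq:moll} then gives $\|Dg(\nu)\|\le2\epsilon$. With \eqref{eq:lin} and \eqref{eq:I}, this proves \eqref{eq:b}.

Finally, \eqref{eq:lin} also holds for $\kappa=k_1+\overline{k_1}$. The transform of this kernel equals $1$ on $[-\log T,\log T]$, which contains all the numbers $\nu-\log(na/b)$ with $n\le5T$. Since $F$ is real, it follows that
\[F(t)=2\Re\int F(t+u)k_1(u)\,du+O(T^{-1/20}).\]
So the estimate for $\kappa=k_1$ proves \eqref{eq:c}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Assume $\|D\|=1$ and restrict $\mu$ to $[T,3T]$. Apply \eqref{eq:c} to $D(z^{-u})$ for $|u|\le T/2$, and use the decay of $k$ for larger $u$. This gives $\iint F(t+u)^2k(u)\,du\,d\mu(t)\ll K$. By this bound, \eqref{eq:a} and \eqref{eq:b}, all $t$ outside a set of $\mu$-measure $O(\epsilon)$ satisfy
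\[\int|F(t+u)|k(u)\,du\ge\frac34,\quad\left|\int F(t+u)k(u)\,du\right|\le\frac14,\quad\int F(t+u)^2k(u)\,du\le\frac K\epsilon.\]
For such $t$, the positive and negative parts of $F(t+u)$ each have integral at least $1/4$ against $k$. By Cauchy--Schwarz, for both signs,
\begin{equation}\label{eq:both}
\int\one\big(\pm F(t+u)\ge\tfrac18\big)k(u)\,du\ge\frac{\epsilon}{64K}=:2\rho.
\end{equation}

It remains to remove the mollifier. From now on constants may depend on $\epsilon$ and $\delta$. Choose $A$ so that $k$ has mass at most $\rho/2$ outside $|u|\le A/\log T$. For $u$ in this range put
\[\Sigma(t,u)=\sum_je^{-6j/5}|Q_j[t+u]|^2+\big(\log|\zeta_Y[t+u]|-P_X[t]\big)^2.\]
We claim that $\int\Sigma(t,u)\,d\mu(t)\ll1$. For the sum over $j$ this follows from \eqref{eq:mv} and Lemma~\ref{lem:err}. For the other term, note that $|p^{-ilu}-\one(p\le X)|\ll\log p/\log T$ for $p\le Y$ and $l=1,2$. Hence
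\[\log|\zeta_Y[t+u]|-P_X[t]=\Re\sum_{p\le Y}c_pp^{-it}+O(1),\qquad c_p\ll\frac{\log p}{\sqrt p\,\log T}.\]
Lemma~\ref{lem:exp}, applied to $\pm c_p$ with $\sigma=1/\log T$, gives $\|D\,\Re\sum c_pz_p\|\ll1$. The claim now follows from \eqref{eq:mv}.

Apply Markov's inequality first in $t$ and then in $u$. Outside a further set of $t$ of $\mu$-measure $\epsilon$, we have $\Sigma(t,u)\ll1$ for all $|u|\le A/\log T$ except on a set of $k$-mass at most $\rho/2$.

If $\Sigma(t,u)\ll1$, then $Q_j[t+u]\ll e^{3j/5}$ for all $j$. Since $\ell_j\ge e^{3j/4}$, this gives $\EE[t+u]\ll1$. By \eqref{eq:moll},
\[|M[t+u]|^2\ll|\zeta_Y[t+u]|^{-1}\ll e^{-P_X[t]}.\]
Combining this with \eqref{eq:both}, for each sign we have $Z^\pm(t+u)\gg e^{P_X[t]}$ on a set of $|u|\le A/\log T$ of $k$-mass at least $\rho$. Since $k\ll\log T$, that set has measure $\gg1/\log T$.
\end{proof}

\section{Proof of Theorem~\ref{thm:comp}}\label{sec:comp}
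Implied constants in this section are absolute. Put
\[w_h=e^{\beta(P_X(z^h)-V)},\qquad W=\sum_{h\in\HH}w_h,\qquad\Psi_h=\sqrt{\frac{w_h}{\max(1,W)}}.\]
Then $|\Psi|^2=\min(1,W)$. Writing $\varpi=\|\Psi\|^2$, we have
\[\|\Psi\|_4^4\le\varpi,\qquad\varpi\ge\PP\Big(\max_{h\in\HH}P_X(z^h)\ge V\Big).\]
Since $|\partial_pP_X(z^h)|\le2/\sqrt p$ for every $h$, the derivatives $\partial_p\log w_h$ and $\partial_p\log W$ are at most $2\beta/\sqrt p$ in modulus. Therefore $|\partial_p\Psi_h|\le2\beta p^{-1/2}\Psi_h$ almost everywhere.

Let $\Lambda$ and $R$ be given by Proposition~\ref{prop:res} with $2\beta$ in place of $\beta$, and let $\eta$ be given by Proposition~\ref{prop:sign}. Choose $\delta$ so that
\[\delta\Lambda\le\eta,\qquad\delta\big(2\Lambda+26K(\Lambda,\epsilon)\big)\le\half.\]
This choice depends only on $\beta$ and $\epsilon$. Applying \eqref{eq:mv} to each $R_h$ and each $R_hR_{h'}$, we get
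\begin{equation}\label{eq:R}
\E_T|R[\tau]|^2=(1+O(\epsilon))\varpi,\qquad\E_T|R[\tau]|^4\le(1+O(\epsilon))\varpi.
\end{equation}
Proposition~\ref{prop:sign}, applied to $D(z)=R_h(z^{-h})$, gives a constant $C_1$ with
\begin{equation}\label{eq:bad1}
\sum_h\E_T|R_h[\tau]|^2\,\one\big(\tau+h\notin\GG(P_X[\tau+h],C_1)\big)\ll\epsilon\varpi.
\end{equation}

Next let $\alpha=\epsilon/B$ and
\[\varphi(x)=\frac1\alpha\int_{-\alpha}^\alpha(1-\cos\xi x)\,d\xi=2\left(1-\frac{\sin\alpha x}{\alpha x}\right).\]
Then $0\le\varphi\le3$, with $\varphi(x)\ge1$ for $|x|\ge2/\alpha$ and $\varphi(x)\le\epsilon^2$ for $|x|\le B$. By Lemma~\ref{lem:char} and the bound $\|R-\Psi\|\le\epsilon\|\Psi\|$,
\begin{align}
\sum_h\E_T|R_h[\tau]|^2\,\one\big(P_X[\tau+h]<V-2/\alpha\big)
&\le\sum_h\E|R_h|^2\varphi(P_X(z^h)-V)+O(\epsilon\varpi)\notag\\
&\le\sum_h\E\,\Psi_h^2\,\varphi(P_X(z^h)-V)+O(\epsilon\varpi)\notag\\
&\le3\Delta+O(\epsilon\varpi).\label{eq:bad2}
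\end{align}

Put $C=C_1+2/\alpha$ and
\[N=\sum_h|R_h[\tau]|^2\,\one\big(\tau+h\in\GG(V,C)\big).\]
By \eqref{eq:R}, \eqref{eq:bad1} and \eqref{eq:bad2},
\[\E_TN\ge(1-O(\epsilon))\varpi-3\Delta,\qquad\E_TN^2\le(1+O(\epsilon))\varpi.\]
Since $\one(N>0)\ge2N-N^2$, we conclude that $\PP_T(N>0)\ge(1-O(\epsilon))\varpi-6\Delta$. Replacing $\epsilon$ by a small multiple of itself completes the proof.\qed

\section{Proofs of Theorems~\ref{thm:max} and~\ref{thm:tail}}\label{sec:main}
Only estimates for the random model remain. Write $\LL=\log_2T$. Fix $\theta\ge0$ and $\delta\in(0,1)$, and put
\[X=T^\delta,\quad\omega=\sqrt{1+\theta},\quad m=\log A_\theta(T),\quad\HH=\frac{\mathbb Z}{\log X}\cap\left[\frac H4,\frac{3H}4\right].\]
For a real vector $x=(x_h)_{h\in\HH}$ let $\Phi_b(x)=b^{-1}\log\sum_he^{bx_h}$. Let $P$ denote the vector $(P_X(z^h))_{h\in\HH}$.

For $\theta=0$ we use the following result of Ding, Roy and Zeitouni. It is the one-dimensional case of their statements, with the field divided by $\sqrt2$.

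\begin{lem}[Proposition~1.1 and Theorem~1.2 of \cite{DRZ}]\label{lem:drz}
Let $(\Gamma_a)_{1\le a\le N}$ be centred Gaussian vectors with
\[\E\,\Gamma_a\Gamma_{a'}=\half\log\frac{N}{1+|a-a'|}+O(1),\]
and let $m_N=\log N-\frac34\log_2N$. Then $\max_a\Gamma_a-m_N$ is tight as $N\to\infty$. Moreover, for $y\ge0$ and every set $\mathcal A$ of indices,
\[\PP\Big(\max_{a\in\mathcal A}\Gamma_a\ge m_N-y\Big)\ll(|\mathcal A|/N)^{1/2}e^{2y}.\]
\end{lem}

\begin{lem}\label{lem:model}
For every fixed $b\ge7\omega$, the variables $\Phi_b(P)-m$ are tight as $T\to\infty$.
\end{lem}
\begin{proof}
Let $g_p$ be independent standard complex Gaussians. For a large fixed $p_0$ put
\[\Gamma_h=\Re\sum_{p_0<p\le X}g_pp^{-1/2-ih}.\]
We compare $P$ with $\Gamma$ by Lindeberg's method, in the manner of \cite{Ch}. The first three derivatives of $\Phi_b$ are, up to powers of $b$, cumulants of a probability measure on $\HH$. So they are $O_b(1)$ as multilinear forms for the supremum norm.

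Replace the term of $p$ in $P$ by its term in $\Gamma$, one prime at a time. Both terms have mean zero, their parts of size $p^{-1/2}$ have the same covariance, and the remaining part is $O(1/p)$. By Taylor's formula, the expectation of any translate of a fixed smooth cutoff function of $\Phi_b$ changes by $O_b(p^{-3/2})$. The primes $p\le p_0$ change $\Phi_b(P)$ by $O(\sqrt{p_0})$. Hence
\[\PP\big(|\Phi_b(P)-m|>x+O(\sqrt{p_0})\big)\le\PP\big(|\Phi_b(\Gamma)-m|>x\big)+O_b(p_0^{-1/2}).\]
So it suffices, given $\epsilon>0$ and any sufficiently large $p_0$, to find $x$ such that the last probability is $O(\epsilon)$ for large $T$.

The covariance of $\Gamma_h$ and $\Gamma_{h'}$ is $\varrho(h-h')$, where
\[\varrho(u)=\half\sum_{p_0<p\le X}\frac{\cos(u\log p)}p.\]
By the prime number theorem, with constants depending on $p_0$ and $\delta$,
\begin{equation}\label{eq:cov}
v:=\varrho(0)=\half\LL+O(1),\qquad\varrho(u)=\half\log\frac1{|u|}+O(1)\quad\Big(\frac1{\log X}\le|u|\le2\Big).
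\end{equation}

\smallskip
\emph{The case $\theta=0$.} By \eqref{eq:cov}, Lemma~\ref{lem:drz} applies, with $m_N=m+O(1)$. Thus $\max\Gamma_h-m$ is tight, which bounds $\Phi_b(\Gamma)$ from below.

Choose $\mathcal A$ independently of $\Gamma$, keeping each point independently with probability $e^{-6y}$. If at least $e^{6y}$ points have $\Gamma_h\ge m-y$, then $\mathcal A$ contains one of them with probability at least $1-1/e$. By Lemma~\ref{lem:drz}, the probability that there are so many points is $\ll e^{-3y}e^{2y}=e^{-y}$. Sum this over the integers $y\ge y_0$. Together with the tightness of the maximum, it shows that $\sum_he^{b(\Gamma_h-m)}$ is bounded in probability for $b\ge7$.

\smallskip
\emph{The case $\theta>0$.} Here $m/v\to2\omega$ and $|\HH|\,v^{-1/2}e^{-m^2/(2v)}\asymp1$. So for all real $x$, the expected number of $h$ with $\Gamma_h\in[m+x,m+x+1]$ is $\ll e^{-mx/v}$. This bounds $\max\Gamma_h-m$ from above in probability. As $b>2\omega$, it then does the same for $\Phi_b(\Gamma)-m$.

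For the lower bound, fix a large $y$ and let $E_h$ be the event $\Gamma_h\in[m-y,m-y+1]$. Then $\Xi:=\sum_h\PP(E_h)\asymp e^{2\omega y}$ for large $T$. We use the second moment method, treating distant and close pairs separately.

Let $x_1=\exp((\log H)^3)$ and $S(u)=\sum_{p_0<p\le x_1}p^{-1}\cos(u\log p)$. For $1\le|u|\le H$, the prime number theorem with its classical error term gives $2\varrho(u)=S(u)+o(1)$. Also $S(u)\ll\log\LL$. The formula for the bivariate Gaussian density now shows that
\[\PP(E_h\cap E_{h'})=(1+o(1))\,\PP(E_h)\PP(E_{h'})\,e^{2\omega^2S(h-h')}\qquad(|h-h'|>1).\]
By \cite{MV}, the part of $S$ with $p>w$ has mean square $\ll w^{-1}+H^{-1/2}$ on $[0,H]$. Taking $\log_2w=s-O(1)$, we see that $|S|>s$ on a proportion $\ll\exp(-e^{s-O(1)})+H^{-1/2}$ of $[0,H]$. So every fixed exponential moment of $|S|$ is bounded, uniformly in $p_0$.

Taking $w=p_0$ and using Cauchy--Schwarz, we find that $|e^{2\omega^2S}-1|$ has mean $O_\theta(p_0^{-1/2})+o(1)$ on $[0,H]$. Since $S'\ll\log x_1=o(\log X)$, the same holds for its mean over the differences $h-h'$. Thus, for large $p_0$,
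\begin{equation}\label{eq:far}
\sum_{|h-h'|>1}\PP(E_h\cap E_{h'})\le(1+\epsilon)\Xi^2.
\end{equation}

Now let $L_h$ count the $h'$ with $|h'-h|\le1$ for which $E_{h'}$ occurs. The variables $\Gamma'_{h'}=\Gamma_{h'}-v^{-1}\varrho(h'-h)\Gamma_h$ are independent of $\Gamma_h$. Consider the $O(e^j)$ points with $|h'-h|\le1$ and $e^j\le|h'-h|\log X<e^{j+1}$. By \eqref{eq:cov}, on $E_h\cap E_{h'}$ we have
\[\Gamma'_{h'}\ge(\omega+o(1))j-O(1).\]
On this set of points, the variances of the $\Gamma'_{h'}$ and of their differences are at most $j+O(1)$. The Sudakov--Fernique inequality, applied against independent Gaussians of variance $j/2+O(1)$, gives $\E\max\Gamma'_{h'}\le j+O(1)$. Since $\omega>1$, Gaussian concentration shows that, conditionally on $E_h$, one of these events $E_{h'}$ occurs with probability $\ll e^{-cj}$, where $c=c(\theta)>0$. Hence there is an $L_0$, independent of $y$, such that $\PP(L_h>L_0\mid E_h)\le\epsilon$ for large $T$.

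Let $N=\sum_h\one(E_h)\one(L_h\le L_0)$. Then $\E N\ge(1-\epsilon)\Xi$, and by \eqref{eq:far},
\[\E N^2\le L_0\Xi+(1+\epsilon)\Xi^2.\]
Choose $y$ so that $\Xi\ge L_0/\epsilon$. By Cauchy--Schwarz, $N>0$ with probability $1-O(\epsilon)$, and on this event $\Phi_b(\Gamma)\ge m-y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Take $b=7\omega$ and $\beta=2b$, and let $\delta$ be given by Theorem~\ref{thm:comp}. We have
\[2\Phi_{2b}(P)-\Phi_b(P)\le\max_{h\in\HH}P_X(z^h)\le\Phi_b(P).\]
By Lemma~\ref{lem:model} there is a $y$ such that, with probability at least $1-\epsilon$,
\[m-y\le\max_{h\in\HH}P_X(z^h)\le\Phi_b(P)\le m+y.\]
Put $V=m-y$ and take $B>2y$. On this event no $h$ has $P_X(z^h)>V+B$, and
\[\sum_{P_X(z^h)<V-B}e^{\beta(P_X(z^h)-V)}\le e^{-bB}e^{b(\Phi_b(P)-V)}\le e^{-b(B-2y)}.\]
So $\Delta\le2\epsilon$ for large $B$. By Theorem~\ref{thm:comp}, with $\PP_T$-probability $1-O(\epsilon)$ there is an $h\in[H/4,3H/4]$ with $\tau+h\in\GG(m-y,C)$. After renaming the constants, this is (A). Part (B) follows from (A) and \eqref{eq:upper}.
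\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Apply Theorem~\ref{thm:comp} with $\HH=\{0\}$, $\epsilon=\half$ and $\beta=4\alpha_2+1$. Let $V=\alpha\LL$ with $\alpha_1\le\alpha\le2\alpha_2$.

By independence, $\E e^{2\alpha P_X}\asymp e^{\alpha^2\LL}$. Under the probability measure with density proportional to $e^{2\alpha P_X}$, the terms of $P_X$ remain independent. Their sum has mean $V+O(1)$ and variance $\half\LL+O(1)$, and their third absolute moments have bounded sum. By the Berry--Esseen theorem, the distribution function of $P_X$ under this measure is Gaussian up to $O(\LL^{-3/2})$. Hence, for all integers $j$,
\[\PP(V+j\le P_X\le V+j+1)\ll e^{-2\alpha j}G,\qquad G:=\LL^{-1/2}e^{-V^2/\LL},\]
and $\PP(P_X\ge V)\gg G$. It follows that $\Delta\ll(e^{-2\alpha_1B}+e^{-B})G$.

For a large fixed $B$, Theorem~\ref{thm:comp} now gives $\PP_T(\tau\in\GG(V,C))\gg G$. By the definition of $\GG(V,C)$ and Fubini's theorem,
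\[\meas\{t\in[T-1,2T+1]:\ Z^\pm(t)\ge e^{V-C}\}\gg TG.\]
The two end intervals contribute $O(1)$. Replacing $V$ by $V+C$ proves (A).

For (B), use (A) in the range $|V-q\LL|\le\sqrt\LL$:
\[\int_T^{2T}Z^\pm(t)^{2q}dt\gg\frac T{\sqrt\LL}\int_{q\LL-\sqrt\LL}^{q\LL+\sqrt\LL}e^{2qV-V^2/\LL}\,dV\gg Te^{q^2\LL}.\qedhere\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} L.-P. Arguin and E. Bailey, Large deviation estimates of Selberg's central limit theorem and applications, IMRN (2023); arXiv:2202.06799.
\bibitem{ABRo} L.-P. Arguin, E. Bailey and A. Roberts, Conditional upper bounds for large deviations and moments of the Riemann zeta function, arXiv:2604.25579.
\bibitem{ABBRS} L.-P. Arguin, D. Belius, P. Bourgade, M. Radziwi{\l}{\l} and K. Soundararajan, Maximum of the Riemann zeta function on a short interval of the critical line, Comm. Pure Appl. Math. 72 (2019).
\bibitem{ABR1} L.-P. Arguin, P. Bourgade and M. Radziwi{\l}{\l}, The Fyodorov--Hiary--Keating conjecture. I, arXiv:2007.00988.
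\bibitem{ABR2} L.-P. Arguin, P. Bourgade and M. Radziwi{\l}{\l}, The Fyodorov--Hiary--Keating conjecture. II, arXiv:2307.00982.
\bibitem{AC} L.-P. Arguin and N. Creighton, Lower bounds for the large deviations and moments of the Riemann zeta function on the critical line, arXiv:2603.01711.
\bibitem{ADH} L.-P. Arguin, G. Dubach and L. Hartung, Maxima of a random model of the Riemann zeta function over intervals of varying length, Ann. Inst. Henri Poincar\'e Probab. Stat. 60 (2024).
\bibitem{AOR} L.-P. Arguin, F. Ouimet and M. Radziwi{\l}{\l}, Moments of the Riemann zeta function on short intervals of the critical line, Ann. Probab. 49 (2021).
\bibitem{BS} A. Bondarenko and K. Seip, Large greatest common divisor sums and extreme values of the Riemann zeta function, Duke Math. J. 166 (2017).
\bibitem{Ch} S. Chatterjee, A generalization of the Lindeberg principle, Ann. Probab. 34 (2006).
\bibitem{DRZ} J. Ding, R. Roy and O. Zeitouni, Convergence of the centered maximum of log-correlated Gaussian fields, Ann. Probab. 45 (2017); arXiv:1503.04588.
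\bibitem{EI} A. Eskenazis and P. Ivanisvili, Polynomial inequalities on the Hamming cube, Probab. Theory Related Fields 178 (2020).
\bibitem{FHK} Y. V. Fyodorov, G. A. Hiary and J. P. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, Phys. Rev. Lett. 108 (2012).
\bibitem{GI} S. M. Gonek and A. Ivi\'c, On the distribution of positive and negative values of Hardy's $Z$-function, J. Number Theory 174 (2017).
\bibitem{Ha1} A. J. Harper, Sharp conditional bounds for moments of the Riemann zeta function, arXiv:1305.4618.
\bibitem{Ha2} A. J. Harper, On the partition function of the Riemann zeta function, and the Fyodorov--Hiary--Keating conjecture, arXiv:1906.05783.
\bibitem{HRS} W. Heap, M. Radziwi{\l}{\l} and K. Soundararajan, Sharp upper bounds for fractional moments of the Riemann zeta function, Q. J. Math. 70 (2019).
\bibitem{HS} W. Heap and K. Soundararajan, Lower bounds for moments of zeta and $L$-functions revisited, Mathematika 68 (2022).
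\bibitem{HMV} A. M. Hossain, K. Mahatab and A. Vatwani, Large values of Hardy's function from the Selberg class, arXiv:2610.36885.
\bibitem{Ma} K. Mahatab, Large positive and negative values of Hardy's $Z$-function, arXiv:1807.08554.
\bibitem{MN} M. Mendel and A. Naor, Nonlinear spectral calculus and super-expanders, Publ. Math. IH\'ES 119 (2014).
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, Hilbert's inequality, J. London Math. Soc. (2) 8 (1974).
\bibitem{Na} J. Najnudel, On the extreme values of the Riemann zeta function on random intervals of the critical line, Probab. Theory Related Fields 172 (2018).
\bibitem{RS} M. Radziwi{\l}{\l} and K. Soundararajan, Moments and distribution of central $L$-values of quadratic twists of elliptic curves, Invent. Math. 202 (2015).
\bibitem{Se} A. Selberg, On the zeros of Riemann's zeta-function, Skr. Norske Vid. Akad. Oslo I (1942), no.~10.
\bibitem{So} K. Soundararajan, Extreme values of zeta and $L$-functions, Math. Ann. 342 (2008).
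\bibitem{St} E. M. Stein, Topics in Harmonic Analysis Related to the Littlewood--Paley Theory, Princeton University Press, 1970.
\bibitem{Ti} E. C. Titchmarsh, The Theory of the Riemann Zeta-Function, 2nd ed., Oxford University Press, 1986.
\end{thebibliography}

\end{document}
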